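\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pt}{\mathbf{pt}}
\newcommand{\act}{\mathsf{a}}
\newcommand{\MF}{\mathrm{MF}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\pr}{\mathrm{pr}}
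\newcommand{\wt}{\mathrm{wt}}

\title[Mirror symmetry for hypersurfaces in abelian varieties]{Homological
mirror symmetry for ample hypersurfaces in abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove homological mirror symmetry for every smooth ample hypersurface in
an abelian variety of dimension at least three, and in particular for smooth
theta divisors. The hypersurface is a compact manifold of general type, which
we equip with a K\"ahler form in its canonical class. We show that its Fukaya
category is derived equivalent to the category of matrix factorizations on a
semistable model of a product of Tate curves. This is the mirror proposed by
Abouzaid, Auroux and Katzarkov, with no correction terms and no undetermined
mirror map. The proof lifts Lagrangian spheres from the hypersurface to the
abelian variety, where they become matrix factorizations built out of
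Lagrangian sections.
\end{abstract}

\maketitle

\section{Introduction}

Mirror symmetry is expected to pair a manifold of general type with a
Landau-Ginzburg model, that is, a space $Y$ with a function $W$ \cite{KKOY}.
Abouzaid, Auroux and Katzarkov \cite{AAK} derived such models from the
Strominger-Yau-Zaslow picture, for hypersurfaces in toric varieties and in
abelian varieties. The statement that their construction is meant to support
is Kontsevich's homological mirror symmetry conjecture: the Fukaya category
of the hypersurface should be the category of matrix factorizations of $W$.

For hypersurfaces in $(\C^*)^n$ the conjecture is now well understood
\cite{Lee,GS}, by methods which rely on exactness. For compact manifolds of
general type, the published results that we know of concern Riemann surfaces.
They are due to Seidel \cite{SeGenus2}, Efimov \cite{Ef}, and Pascaleff and
Sibilla \cite{PS1}. In higher dimensions, Fukaya categories of Fano and
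Calabi-Yau hypersurfaces have been computed by removing a divisor and
classifying the deformations that can arise when it is put back
\cite{Sh,GHHPS}.

Here we prove the conjecture for hypersurfaces in abelian varieties, in every
dimension from two on and for every polarization type. Instead of removing a
divisor from the hypersurface $H$, we use the fact that $H$ is itself a
divisor in an abelian variety $V$. Floer theory in $V$ relative to $H$ is
linear over $\C[[q]]$, where $q$ records intersections with $H$, and it is
mirror to a degenerating family $Y$ of abelian varieties. A Lagrangian
submanifold of $H$ determines a Lagrangian circle bundle in $V$. This circle
bundle bounds small discs meeting $H$ once, so that its curvature is $\pm q$.
It should therefore be a matrix factorization of $\pm q$ on $Y$. We show that
this is literally true for a generating set of spheres.

\subsection{Statement of the results}

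Fix positive integers $d_1,\dots,d_n$. The Tate curve
$\mathbb{G}_m/q^{d_i\Z}$ has a regular model over $\C[[q]]$ whose special
fiber is a cycle of $d_i$ rational curves. Let $Y$ be the small resolution
of the fiber product of these $n$ models described in \S\ref{ss:mirror}. It is
regular of dimension $n+1$, and its special fiber $Y_0$ has normal crossings.
Denote by $\Lambda$ the Novikov field over $\C$, with parameter $T$, and by
$Y_\Lambda$ the base change of $Y$ to $\Lambda[[q]]$. We write $D^\pi$ for the
split-closed triangulated envelope.

\begin{theorem}\label{thm:main}
Let $H$ be a smooth ample hypersurface of type $(d_1,\dots,d_n)$ in a complex
abelian variety of dimension $n\ge 3$, equipped with a K\"ahler form in the
class $c_1(K_H)$. Then there is a quasi-equivalence of\/ $\Z/2$-graded
$A_\infty$-categories over $\Lambda$,
$$D^\pi\F(H)\simeq D^\pi\MF(Y_\Lambda,\pm T^{-1}q).$$
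In particular, $D^\pi\F(H)$ is the idempotent completion of the category of
singularities of\/ $Y_0\otimes\Lambda$.
\end{theorem}

The sign depends only on $n$ and on orientation conventions, and the
automorphism $T^a\mapsto e^{i\pi a}T^a$ of $\Lambda$ reverses it. After the
substitution $q=Tv_0$, the pair $(Y_\Lambda,-T^{-1}q)$ is the mirror
$(Y,-v_0)$ of \cite[Theorem 10.4]{AAK}, completed along its singular fiber.

\begin{corollary}\label{cor:main}
The Fukaya category of $H$ is homologically smooth and proper, and is
split-generated by finitely many Lagrangian spheres. The closed-open map
gives an isomorphism of rings
$$H^*(H;\Lambda)\cong HH^*\bigl(\MF(Y_\Lambda,\pm T^{-1}q)\bigr).$$
\end{corollary}

The spheres are embedded if all $d_i\ge 3$. In general they are immersed and
become embedded in a finite cover, and we allow such objects in $\F(H)$; see
\S\ref{ss:fukaya}.

Theorem \ref{thm:main} is also an instance of an expectation of Lekili and
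Ueda \cite{LU}, developed in \cite{PS2}: the Fukaya category of an ample
divisor in a Calabi-Yau manifold should be the category of singularities of
the mirror of its complement.

\begin{remark}
We only treat the canonical K\"ahler class, whereas \cite{AAK} allows certain
others. We also say nothing about the opposite direction of mirror symmetry,
in which $H$ is the complex manifold; for this see \cite{Ca,ACLL}.
\end{remark}

Several ingredients come from earlier work. Circle bundles over Lagrangians
in a divisor were introduced by Biran. Their Floer cohomology was compared
with that of the base by Biran and Khanevsky \cite{BK}, and their small discs
appear in \cite[Proposition 7.10]{AAK}. Our Lagrangian sections are periodic
versions of those of Abouzaid \cite{Ab1}, and our spheres come from Viro's
patchworking. The relation between sections and theta functions is due to
Fukaya and to Kontsevich and Soibelman \cite{Fu,KS}; see also \cite{AZ}. Its
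extension over $q=0$ is due to Lekili and Perutz \cite{LP} for elliptic
curves, and \cite{BH} contains related results for toric degenerations. The
main new steps are Propositions \ref{prop:lift} and \ref{prop:iso}.

\subsection{A reader's guide}

Section \ref{s:review} collects two generation theorems that we quote.
Section \ref{s:notations} describes $Y$ and a convenient model for $H$. In
Section \ref{s:lagrangians} we construct the Lagrangian submanifolds that we
need, and set up Floer theory relative to $H$.

The argument then has three parts. Section \ref{s:pair} matches Lagrangian
sections with line bundles on $Y$. Section \ref{s:lift} shows that passing
from spheres to circle bundles preserves the $A_\infty$-structure to any
prescribed order. Section \ref{s:mf} identifies each circle bundle with a
matrix factorization made of two sections. These parts are assembled in
Section \ref{s:proof}, and Section \ref{s:examples} discusses theta divisors.

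\section{Review of the two categories}\label{s:review}

\subsection{The Fukaya category}\label{ss:fukaya}

Let $(H,\omega)$ be a closed connected K\"ahler manifold with
$\omega|_{\pi_2(H)}=0$. This holds in the situation of Theorem
\ref{thm:main}, since $[\omega]$ is restricted from a torus. An object of
$\F(H)$ is a closed oriented spin Lagrangian with a unitary local system,
which bounds no nonconstant holomorphic disc for some compatible almost
complex structure. It may be immersed, provided that it lifts to an embedding
in a finite cover of $H$. Since discs lift to covers, there is no bubbling of
any kind, and the construction of \cite{SeBook} gives a $\Z/2$-graded
$A_\infty$-category. Its operations $\m_d$ count rigid solutions $u$ of
Floer's equation on discs with $d$ inputs and one output, which we call
\emph{polygons}. The weight of $u$ is $T^{E(u)}$ times the holonomy, where
$E(u)$ is the topological energy.

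Let $H'\to H$ be a finite Galois cover with group $G$. Take a collection of
Lagrangians in $H'$ together with their translates, which we regard as
distinct objects, and choose Floer and perturbation data equivariantly. The
\emph{orbit category} has morphism spaces $\bigoplus_{g\in G}CF(L,gL')$. By
the doubling argument of \cite[\S 10a]{SeBook}, it does not depend on the
data up to quasi-isomorphism. Using data pulled back from $H$, we see that it
is the subcategory of $\F(H)$ formed by the images of the given Lagrangians.

\begin{theorem}[Ganatra \cite{Ga2}, Sanda \cite{Sa}]\label{thm:autogen}
Let $\cA\subset\F(H)$ be a nonzero, homologically smooth full subcategory with
finitely many objects. Then $\cA$ split-generates $\F(H)$, and the
closed-open map $H^*(H;\Lambda)\to HH^*(\cA)$ is an isomorphism.
\end{theorem}

We recall why automatic generation takes this form when the quantum product
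is classical. The open-closed map $HH_*(\cA)\to H^*(H;\Lambda)$ is a map of
$H^*(H;\Lambda)$-modules and is dual to the closed-open map. By the Cardy
relation, it takes the Mukai pairing to the intersection pairing up to sign.
(See \cite{Ga2} and \cite[\S 2]{Sh}, where monotonicity serves to control
bubbling and to dispense with $\Lambda$; for arbitrary closed manifolds see
\cite{AFOOO}.) The Mukai pairing of a smooth and proper category is
nondegenerate \cite{Shk}. So the open-closed map is injective, and its image
is a nonzero ideal on which the intersection pairing is nondegenerate. Such
an ideal contains the point class, hence an element with nonzero component
in degree $0$, hence the unit. Abouzaid's criterion \cite{Ab2} then applies.

\subsection{Matrix factorizations}

Let $X$ be a connected regular scheme, projective over a power series ring
over a field, and let $W$ be a nonzero function on $X$ with zero scheme
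$X_0$. We denote by $\MF(X,W)$ the $\Z/2$-graded dg category of
factorizations of $W$ by vector bundles, with \v Cech complexes as morphism
spaces. Taking cokernels identifies its homotopy category with the category
of singularities $D_{sg}(X_0)=D^b\mathrm{Coh}(X_0)/\mathrm{Perf}(X_0)$
\cite{Or,LinP}. The thick $\mathrm{Perf}(X_0)$-submodules of $D_{sg}(X_0)$
are classified by their supports, which gives the following statement.

\begin{theorem}[Stevenson \cite{St}]\label{thm:stevenson}
If the localization of $E\in D_{sg}(X_0)$ at every singular point of $X_0$ is
nonzero, then the objects $E\otimes P$, $P\in\mathrm{Perf}(X_0)$,
split-generate $D_{sg}(X_0)$.
\end{theorem}

\section{Notations and constructions}\label{s:notations}

Let $M=\Z^n$, with dual lattice $M^\vee$, and let
$\Gamma=\bigoplus d_i\Z\subset M$. Set $\Gamma'=\Gamma$ if all $d_i\ge3$, and
$\Gamma'=3\Gamma$ otherwise. Set $G=\Gamma/\Gamma'$ and $R=\C[[q]]$. The word
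\emph{periodic} will mean $\Gamma'$-periodic.

The hyperplanes $\xi_i-\xi_j\in\Z$, where $0\le i<j\le n$ and $\xi_0=0$, cut
$M_\R$ into unimodular simplices. The vertices of the closed star of any
lattice point are distinct modulo $\Gamma'$. Let $b_\alpha:M_\R\to[0,1]$ be
the barycentric coordinate of $\alpha\in M$, and for $\psi:M\to\R$ let
$\bar\psi=\sum\psi(\alpha)b_\alpha$. We call $\psi$ \emph{ample} if
$\bar\psi$ is convex and its domains of linearity are the $n$-simplices. The
quadratic form
$$\rho(\alpha)=\sum_{0\le i<j\le n}(\alpha_i-\alpha_j)^2\qquad(\alpha_0=0)$$
is ample. Define $B:M\to M^\vee$ by
$\rho(\alpha+\beta)=\rho(\alpha)+\langle\alpha,B\beta\rangle+\rho(\beta)$.
A function $\psi$ is \emph{admissible} if $\psi-k\rho$ is periodic for some
$k\in\Z$, and \emph{integral} if it takes integer values.

\subsection{The mirror Landau-Ginzburg model}\label{ss:mirror}

Let $\tilde Y$ be the smooth toric variety whose rays are generated by the
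vectors $(-\alpha,1)$, $\alpha\in M$, and whose cones correspond to the
simplices. The monomial $z^mq^j$ vanishes to order
$j-\langle\alpha,m\rangle$ along the compact toric divisor $D_\alpha$. The
group $\Gamma$ acts on $\tilde Y$ preserving $q$, with
$\gamma D_\alpha=D_{\alpha+\gamma}$. The action on the formal completion
along $q=0$ is free.

For $\psi$ integral and admissible, let
$\O(\psi)=\O(\sum\psi(\alpha)D_\alpha)$. We index its monomial sections by
their divisors. Thus there is one section $s_\mu$ for each function
$\mu:M\to\Z_{\ge0}$ such that $\mu-\psi$ is affine, and
\begin{equation}\label{eq:monomials}
s_\mu s_{\mu'}=s_{\mu+\mu'},\qquad s_{\mu+1}=q\,s_\mu .
\end{equation}
Translation of the functions $\mu$ makes $\O(\psi)$ equivariant under
$\Gamma'$, and $\O(k\rho)$ equivariant under $\Gamma$. Since $\O(\rho)$ is
ample on each $D_\alpha$, the formal quotients by $\Gamma$ and $\Gamma'$
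algebraize to regular schemes $Y$ and $Y'$, flat and projective over $R$.
This is Mumford's construction \cite{Mu}. The map $\varpi:Y'\to Y$ is an
\'etale $G$-cover, and each $D_\alpha$ embeds in $Y'$.

Sections over $Y'$ are invariant formal sections. Hence, for $\psi$ ample,
$H^0(Y',\O(\psi))$ has an $R$-basis consisting of the theta series
\begin{equation}\label{eq:theta}
\vartheta_\mu=\sum_{\gamma\in\Gamma'}s_{\gamma\mu},\qquad
\min\mu=0,\quad \mu\ \text{taken modulo}\ \Gamma'.
\end{equation}
The special fiber of $\tilde Y$ has contractible dual complex and compact
toric strata, so its structure sheaf has no higher cohomology. Therefore
\begin{equation}\label{eq:HO}
H^*(Y'_0,\O)=H^*(\Gamma';\C)=\textstyle\bigwedge^*\Hom(\Gamma',\C).
\end{equation}

Let $\chi_\alpha$ be the indicator function of $\alpha+\Gamma'$. The sections
$s_{\chi_\alpha}$ and $s_{1-\chi_\alpha}$ generate the $R$-modules
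$H^0(Y',\O(\chi_\alpha))$ and $H^0(Y',\O(-\chi_\alpha))$, and their product
is $q$. They define matrix factorizations
$$E'_{\alpha,\psi}=\bigl(\O(\psi-\chi_\alpha)\rightleftarrows\O(\psi)\bigr)
\in\MF(Y',q),$$
with cokernel $\O(\psi)|_{D_\alpha}$. Rescaling one of the two maps, we also
view them as factorizations of any nonzero constant multiple of $q$.

\begin{lemma}\label{l:Bside}
\begin{enumerate}
\item There are finitely many pairs $(\alpha_i,\psi_i)$, with $\psi_i$
integral and periodic, such that the objects
$E_i=\varpi_*E'_{\alpha_i,\psi_i}$ split-generate $\MF(Y_\Lambda,q)$.
\item The category $\MF(Y_\Lambda,q)$ is smooth and proper over $\Lambda$.
\item The endomorphism ring of $E'_{\alpha,\psi}$ has no nontrivial
idempotents.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The sheaf $\O_{D_\alpha}$ fails to be perfect on $Y'_0$ exactly where
$D_\alpha$ meets another component. Finitely many powers of an ample line
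bundle split-generate the perfect complexes. By Theorem \ref{thm:stevenson},
finitely many of the sheaves $\varpi_*(\O(k\rho)|_{D_\alpha})$ therefore
split-generate. The restriction of $\O(\psi)$ to $D_\alpha$ depends only on
the values of $\psi$ on the closed star of $\alpha$, so we may replace
$k\rho$ by a periodic function.

(2) Factorizations of $q$ are contractible where $q$ is invertible. So the
morphism groups are finitely generated torsion modules, and have finite
dimension. For smoothness we repeat the argument used in finite type
\cite{LinP}. Let $Y_2$ be the completed product of two copies of $Y_\Lambda$,
a regular projective scheme over $\Lambda[[q_1,q_2]]$. By the K\"unneth
formula, $(E,F)\mapsto E^\vee\boxtimes F$ embeds
$\MF(Y_\Lambda,q)^{op}\otimes\MF(Y_\Lambda,q)$ fully faithfully into
$\MF(Y_2,q_2-q_1)$. The singular locus of $\{q_1=q_2\}$ is the product of the
singular loci of the two special fibers, so the image split-generates by
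Theorem \ref{thm:stevenson}. In particular it split-generates the structure
sheaf of the diagonal, which represents the diagonal bimodule.

(3) The cohomology sheaf of the endomorphism complex is
$\O/(s_{\chi_\alpha},s_{1-\chi_\alpha})$. This is the structure sheaf of the
toric boundary of $D_\alpha$, which is connected and reduced. Hence every
even endomorphism is a scalar plus a locally null-homotopic one, and the
latter is nilpotent by the \v Cech spectral sequence.
\end{proof}

We fix the pairs $(\alpha_i,\psi_i)$ from now on.

\subsection{A nearly tropical model for the hypersurface}\label{ss:model}

Write the characters of the torus $M^\vee\otimes\C^*$ as
$\mathbf{z}^\alpha=e^{\langle\alpha,x+2\pi i\theta\rangle}$, with
$x\in M^\vee_\R$ and $\theta\in M^\vee_\R/M^\vee$. For $\tau>0$, let $V$ and
$V'$ be its quotients by the translations $x\mapsto x+\tau B\gamma$, for
$\gamma$ in $\Gamma$ and $\Gamma'$ respectively. Set
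$$e^{2\mathcal{K}(x)}=\sum_{\alpha\in M}
e^{2\langle\alpha,x\rangle-2\tau\rho(\alpha)},\qquad
p_\alpha=e^{2\langle\alpha,x\rangle-2\tau\rho(\alpha)-2\mathcal{K}(x)},\qquad
\xi=d\mathcal{K}=\sum p_\alpha\,\alpha .$$
The function $\mathcal{K}$ is strictly convex, and translating $x$ by
$\tau B\gamma$ translates $\xi$ by $\gamma$. So $x\mapsto\xi$ is a
diffeomorphism, and
$$V=(M_\R/\Gamma)\times(M^\vee_\R/M^\vee),\qquad
\omega=\textstyle\sum d\xi_i\wedge d\theta_i=
\frac{i}{\pi}\partial\bar\partial\mathcal{K}$$
is a K\"ahler manifold. For a periodic function $\varphi:M\to\R$, let
$$\Theta_\varphi=\sum_\alpha
e^{2\pi i\varphi(\alpha)-\tau\rho(\alpha)}\mathbf{z}^\alpha,\qquad
F_\varphi=e^{-\mathcal{K}}\Theta_\varphi=\sum_\alpha\sqrt{p_\alpha(\xi)}\,
e^{2\pi i(\langle\alpha,\theta\rangle+\varphi(\alpha))}.$$
The element $\gamma\in\Gamma'$ multiplies $F_\varphi$ by
$e^{2\pi i\langle\gamma,\theta\rangle}$. Thus $\Theta_\varphi$ is a section
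over $V'$ of a Hermitian line bundle $\cL$ with Chern form $\omega$, pulled
back from a polarization of type $(d_1,\dots,d_n)$ on $V$. Let
$H_\varphi\subset V'$ be its zero set. We write $H'=H_0$ and
$H=H'/G\subset V$.

\begin{lemma}\label{l:tropical}
\begin{enumerate}
\item As $\tau\to\infty$, the sum
$\sum_\alpha(1+|\alpha-\xi|)\,|\sqrt{p_\alpha(\xi)}-\sqrt{b_\alpha(\xi)}|$
tends to zero uniformly in $\xi$.
\item Let $\tau$ be large. Suppose that $|c_\beta|\le1$ for all $\beta$, and
that $|c_\alpha|=1$ for some $\alpha$ with $b_\alpha(\xi)\ge 1/16n$. Then
$\sum c_\beta e^{-\tau\rho(\beta)}\mathbf{z}^\beta$ has no degenerate zero
above $\xi$. In particular, every $H_\varphi$ is smooth.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $\rho$ is ample, the function
$\rho(\alpha)-\langle\alpha,x/\tau\rangle$ attains its minimum only at
vertices of a single $n$-simplex $\Delta$. At all lattice points outside
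$\Delta$ it exceeds its minimum by at least
$c(1+\mathrm{dist}(\alpha,\Delta)^2)$, for some $c>0$. The same $\Delta$, with
$c/2$, works for all nearby values of $x/\tau$. By compactness of
$M^\vee_\R/B\Gamma$ we can therefore choose $\Delta$ so that $c$ is uniform.
The $p_\alpha$ with $\alpha\notin\Delta$ are then bounded by
$e^{-2c\tau(1+\mathrm{dist}(\alpha,\Delta)^2)}$. Since $\sum p_\alpha=1$ and
$\sum p_\alpha\alpha=\xi$, the remaining $p_\alpha$ are uniformly close to
the barycentric coordinates of $\xi$.

(2) At a degenerate zero we have
$\sum c_\beta\sqrt{p_\beta}\,e^{2\pi i\langle\beta,\theta\rangle}l(\beta)=0$
for every affine function $l$. Choose $l$ to agree with $b_\alpha$ on a
simplex containing $\xi$. Replacing $p_\beta$ by $b_\beta$ leaves a single
term, of modulus $\sqrt{b_\alpha(\xi)}$. This contradicts (1).
\end{proof}

We fix $\tau$ so large that (2) holds and
$\sum|\sqrt{p_\alpha}-\sqrt{b_\alpha}|<1/4$.

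It suffices to prove Theorem \ref{thm:main} for this model. Indeed, all ample
divisors of a given type occur in one family, whose base is a projective
bundle over a torus bundle over Siegel space. The singular divisors form a
proper analytic subset, so the smooth ones form a connected family. By
adjunction the polarization restricts to $c_1(K_H)$, and Moser's theorem
shows that all the manifolds in Theorem \ref{thm:main} are symplectomorphic
to $(H,\omega)$.

\section{Sections, spheres and circle bundles}\label{s:lagrangians}

\subsection{Lagrangian sections}

Let $c_0=(4n+4)^{-2}$. Choose an even mollifier $\kappa\ge0$ on $M_\R$, with
support so small that $b_\alpha(\xi)>c_0$ implies $b_\alpha>0$ on
$\xi+\mathrm{supp}\,\kappa$. For $\psi$ admissible, define
$$h_\psi=\bar\psi*\kappa,\qquad
g_\psi=(\langle\xi,d\bar\psi\rangle-\bar\psi)*\kappa,\qquad
L_\psi=\{\theta=-dh_\psi(\xi)\}\subset V'.$$
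Then $L_\psi$ is an embedded Lagrangian torus. On any simplex with vertex
$\alpha$ we have $\psi(\alpha)=\bar\psi+\langle\alpha-\xi,d\bar\psi\rangle$.
Averaging this identity gives
\begin{equation}\label{eq:align}
\psi(\alpha)=\langle\alpha,dh_\psi(\xi)\rangle-g_\psi(\xi)
\qquad\text{whenever } b_\alpha(\xi)>c_0.
\end{equation}

The $1$-form $\lambda=\sum\xi_i\,d\theta_i-\frac1{2\pi}d\arg F_0$ is a
well-defined primitive of $\omega$ on $V'\setminus H'$. For a disc $u$ with
boundary in $V'\setminus H'$, it satisfies
\begin{equation}\label{eq:stokes}
\textstyle\int u^*\omega=u\cdot H'+\int_{\partial u}\lambda .
\end{equation}

\begin{lemma}\label{l:sections}
If $\psi-\varphi$ is integral, then $L_\psi$ is disjoint from $H_\varphi$,
and along $L_\psi$ there is a branch of $\frac1{2\pi}\arg F_\varphi$ which
differs from $-g_\psi$ by less than $1/6$. If $\psi$ is integral, then
$\lambda|_{L_\psi}$ is exact.
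\end{lemma}

\begin{proof}
Replace $p_\alpha$ by $b_\alpha$ in $F_\varphi$, and discard the terms with
$b_\alpha\le c_0$. The total error is less than $1/2$. By \eqref{eq:align},
the remaining terms all have phase $e^{-2\pi ig_\psi}$, and their moduli add
up to more than $3/4$. This proves the first claim. It follows that, up to an
exact form, $\lambda|_{L_\psi}$ is the differential of
$$g_\psi-\langle\xi,dh_\psi\rangle+h_\psi=
\int\langle\xi'-\xi,d\bar\psi(\xi')\rangle\,\kappa(\xi-\xi')\,d\xi'.$$
This function is periodic, because translation changes $d\bar\psi$ by a
constant and $\kappa$ is even.
\end{proof}

\subsection{Spheres and circle bundles}\label{ss:spheres}

On the total space of $\pr:\cL|_{H'}\to H'$, let $r$ be $\pi$ times the
squared norm, and let $A$ be the Chern connection form, with period $1$ on
the circles. By the symplectic neighborhood theorem, a neighborhood $\cN$ of
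$H'$ in $V'$ is $G$-equivariantly identified with a disc bundle, carrying the
form
$$(1-r)\,\pr^*\omega+dr\wedge A .$$
We choose the identification to induce a positive multiple of $d\Theta_0$ on
the normal bundle.

Let $\ell\subset H'$ be a Lagrangian sphere. Since $n\ge3$, it is simply
connected, so $\cL|_\ell$ has a parallel unitary trivialization; we fix one.
Extend it over a Weinstein neighborhood of $\ell$ so that the connection is
given by the canonical $1$-form. Rescaling the cotangent fibers by $1-r$ then
gives \emph{product coordinates} near $\ell$, in which
$$V'=T^*\ell\times\C,\qquad H'=T^*\ell\times0,\qquad
\pr^{-1}(\ell)=\ell\times\C .$$

\begin{proposition}\label{prop:spheres}
Let $\alpha\in M$, and let $\psi$ be integral and periodic. There is a
Lagrangian torus $L\subset V'$, Hamiltonian isotopic to $L_0$, with the
following properties.
\begin{enumerate}
\item $\ell=L\cap H'$ is a Lagrangian sphere, and $L=\ell\times\R$ near $\ell$
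in product coordinates.
\item For small $\sigma>0$ there are Hamiltonian push-offs $L^\pm$ of $L$,
which converge to $L$ as $\sigma\to0$ and are equal to
$\ell\times(\R\pm2i\sigma)$ in a fixed neighborhood of $\ell$.
\item $L^+$ and $L^-$ are Hamiltonian isotopic inside $V'\setminus H'$ to
$L_\psi$ and $L_{\psi-\chi_\alpha}$ respectively.
\end{enumerate}
\end{proposition}

\begin{proof}
An isotopy of symplectic submanifolds is induced by a Hamiltonian isotopy:
take a Hamiltonian which vanishes on the submanifold and whose differential
is dual to the normal velocity. Applying this along rays, we obtain
Hamiltonian diffeomorphisms $\Psi_\varphi$ of $V'$, depending smoothly on
$\varphi$, with $\Psi_0=\mathrm{id}$ and $\Psi_\varphi(H_\varphi)=H'$. Set
$$\varphi_s=-\psi+(\tfrac12-s)\chi_\alpha,\qquad
L^{(s)}=\Psi_{\varphi_s}(L_0),\qquad |s|\le\tfrac12 .$$
The exact isotopy $\Psi_{-t\psi}(L_{(1-t)\psi})$, $t\in[0,1]$, joins $L_\psi$
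to $L^{(1/2)}$, and it avoids $H'$ by Lemma \ref{l:sections}. In the same way
$L_{\psi-\chi_\alpha}$ is joined to $L^{(-1/2)}$.

Let $P_1$ be the sum of the $\sqrt{p_\beta}$ over $\beta\in\alpha+\Gamma'$,
and $P_2$ the sum over all other $\beta$. On $L_0$ we have
$F_{\varphi_s}=P_2-e^{-2\pi is}P_1$, which vanishes only where $s=0$ and
$P_1=P_2$. We claim that $\{P_1=P_2\}$ is a transversely cut out sphere
bounding a ball. Where $P_1\ge P_2$ we have $P_1\ge1/2$, so that
$b_\beta>1/16$ for some $\beta\in\alpha+\Gamma'$. We may therefore work in the
open star of $\alpha$. There, the zero sets of the functions
$$\sqrt{p_\alpha}+t(P_1-\sqrt{p_\alpha})-P_2,\qquad t\in[0,1],$$
are nonempty and lie in the compact set $\{b_\alpha\ge1/16\}$. They are cut
out transversely by Lemma \ref{l:tropical}(2). For $t=0$ the equation is
$P_2/\sqrt{p_\alpha}=1$, and its left-hand side is a proper convex function
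of $x$. This proves the claim.

So the family $L^{(s)}$ crosses $H'$ transversely, at $s=0$, along a sphere
$\ell$ which separates $L^{(0)}$. In product coordinates, the tangent space
of $L^{(0)}$ along $\ell$ is the sum of $T\ell$ and a real line in $\C$.
Since $\ell$ is simply connected, we can rotate these lines into $\R$ by a
Hamiltonian which near $\ell$ is $r$ times a function on $T^*\ell$. Its flow
preserves $H'$.

Let $t$ be the real coordinate on $\C$. Near $\ell$ and for small $s$,
$L^{(s)}$ is now the graph over $\ell\times\R$ of the differential of a
function $Q_s$, with $Q_0=O(t^2)$. The graph of $dQ$ avoids $H'$ exactly when
$\partial_tQ\ne0$ along $t=0$. By transversality, after a further rotation by
$\pi$ if necessary, $\partial_tQ_s|_{t=0}$ has the sign of $s$. Define $L$ by
cutting off $Q_0$ so that it vanishes near $t=0$. Define $L^\pm$ by adding to
this function $\pm2\sigma\beta(t)$, where $\beta(t)=t$ near $0$ and $\beta$ is
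locally constant for larger $|t|$. These deformations are exact because
$\ell$ separates. Finally, cut off the small deformation $L^{(\pm s)}$ so
that it agrees with $L^{(0)}$ away from $\ell$. Since the condition
$\pm\partial_tQ|_{t=0}>0$ is convex, linear interpolation joins the result to
$L^\pm$ in the complement of $H'$.
\end{proof}

Applying this to the pairs $(\alpha_i,\psi_i)$ gives spheres $\ell_i$ and
tori $L_i$ and $L_i^\pm$. Let $S\subset\C$ be the round circle of area
$\epsilon$ whose highest point is $i\sigma$, where $\sigma$ is much smaller
than the radius. Thus $S$ encloses the origin and is not centered at it. Our
\emph{circle bundles} are
$$C_i=\ell_i\times S\subset\cN\setminus H'.$$
Note that $C_i$ is disjoint from $L_i^+$. The line $\R-2i\sigma$ meets $S$ in
two points, and cuts off from the disc a thin cap which contains the origin.

\subsection{The relative Fukaya category}\label{ss:relative}

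We define an $R$-linear category $\F(V',H')$. Its objects are the $L_\psi$
with $\psi$ integral, the $L_i^\pm$, the $C_i$, and their $G$-translates. The
$L_\psi$ carry their standard gradings and translation-invariant spin
structures, and we transport these to $L_i^\pm$ using Proposition
\ref{prop:spheres}(3). On $C_i$ we take the product spin structure, where $S$
is framed by its tangent field. We use tame almost complex structures for
which $H'$ is holomorphic, and Hamiltonian vector fields tangent to $H'$. A
polygon $u$ is counted with weight $q^{u\cdot H'}$, where $u\cdot H'\ge0$ by
positivity of intersections. The data are chosen $G$-equivariantly, as in
\S\ref{ss:fukaya}. The one exception is that the $L_{k\rho}$ are treated as
$G$-invariant objects, with data among them pulled back from $V$.

There are no holomorphic spheres, and the tori bound no discs. The group
$\pi_2(V',C_i)=\Z$ is generated by the normal disc, which has area
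$\epsilon$, has Maslov index $2$, and meets $H'$ once. For small $\epsilon$
and a product complex structure near $\ell_i$, the normal discs are the only
holomorphic discs in this class. So the analysis of bubbling is that of the
monotone case \cite[\S 2]{Sh}.

We add homotopy units as in \cite[\S 10]{Ga1} and \cite[\S 4]{Sh}. This
enlarges each $CF(L,L)$ by a strict unit $e^+$ and an element $\mathbf{f}$
with $\m_1\mathbf{f}=e^+-e$, where $e$ is the geometric unit. Neither new
element occurs as the output of a polygon. The result is a strictly unital
curved $A_\infty$-category, with $\m_0=0$ on the tori and
$$\m_0=W_0\,e^+,\qquad W_0=\pm q,$$
on the circle bundles. The sign is that of the standard disc in $\C$, and is
independent of $i$.

We will use two numerical relations. Cut each $C_i$ along $\ell_i$ times a
generic point near the bottom of $S$, and let $\nu(u)$ be the signed number
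of times that $\partial u$ crosses the cuts. Off the cuts, choose gradings and
primitives of $\lambda$. Each generator $x$ then has a degree $|x|\in\Z$ and
an action $\act(x)\in\R$; for $\mathbf{f}$ these are $-1$ and $0$. The period
of $\lambda$ on $S$ is $\epsilon-1$. By \eqref{eq:stokes} and the index
formula, a rigid polygon with inputs $x_1,\dots,x_d$ and output $x_0$
satisfies
\begin{align}
E(u)&=u\cdot H'-(1-\epsilon)\nu(u)+\textstyle\sum_{k\ge1}\act(x_k)-\act(x_0),
\label{eq:energy}\\
|x_0|&=2-d+\textstyle\sum_{k\ge1}|x_k|-2\nu(u).\label{eq:degree}
\end{align}
In particular, the coefficient of each power of $q$ is a finite count.

The next lemma is a simple form of the constructions in \cite{Am}.

\begin{lemma}\label{l:energy}
Let $\eta>0$. If the Floer Hamiltonians are small enough, the perturbation
data can be chosen so that every polygon with $d$ inputs satisfies
$E(u)\ge-\eta(d+1)$.
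\end{lemma}

\begin{proof}
The number $E(u)$ differs from the geometric energy, which is nonnegative, by
the integral of the curvature of the Hamiltonian term. We take that term to
be supported on disjoint strips in the domain, namely the ends and the long
necks. On each strip it is $\beta(s)K_t\,dt$, where $K$ is the Floer
Hamiltonian of the two adjacent labels and $\beta$ is a cut-off function of
total variation at most $2$. An input $\mathbf{f}$ is a capped leg of variable
length, and is treated as a neck. These choices can be made consistently:
$\beta$ is turned off as a neck becomes short, and when forgetting an input
$\mathbf{f}$ makes two strips merge, their cut-off functions are joined.
There are at most $2d+1$ strips, and each contributes at most $2\max|K|$. The
further perturbations needed for transversality are chosen by induction on
$d$, so small that they contribute at most $\eta(d+1)/2$.
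\end{proof}

\section{Mirror symmetry for the pair $(V',H')$}\label{s:pair}

In this section we only consider the tori. They form an uncurved $\Z$-graded
subcategory $\F_{sec}\subset\F(V',H')$, in which every object is isomorphic to
some $L_\psi$.

\begin{lemma}\label{l:theta}
If $\psi'-\psi$ is ample then, for suitable arbitrarily small Floer data,
$CF(L_\psi,L_{\psi'})$ is concentrated in degree $0$ and is isomorphic to
$H^0(Y',\O(\psi'-\psi))$. These isomorphisms take $\m_2$ to the product of
sections.
\end{lemma}

\begin{proof}
The lifts of $L_\psi$ to the universal cover are the graphs of
$-dh_{\psi+m}$, for $m\in M^\vee$. A pair of lifts of $L_\psi$ and
$L_{\psi'}$ thus determines, up to a constant, a function $\mu$ which differs
from $\psi'-\psi$ by an affine function. Pairs of lifts modulo deck
transformations correspond in this way to the basis \eqref{eq:theta}.

The function $h_\mu$ is convex, and differs from a strictly convex quadratic
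function by a periodic one. Adding a small multiple of this difference makes
all the $h_\mu$ strictly convex. We use it, cut off near $H'$, as the Floer
Hamiltonian. Each pair of lifts then contributes one generator, of degree
$0$, located near the set where $dh_\mu=0$. We send it to $\vartheta_\mu$.

Consider three lifts, with successive differences $\mu_1$ and $\mu_2$. If we
ignore $H'$, our tori are Hamiltonian isotopic to affine ones. So the signed
number of triangles bounded by the three lifts is $1$, as in the affine case
\cite{Fu,KS}. It remains to compute $u\cdot H'$, which is the winding number
of $F_0$ along $\partial u$.

At a point where $dh_\mu=0$, equation \eqref{eq:align} shows that $-g_\mu$ is
a value of $\mu$. Averaging the convexity inequality
$\mu(\beta)\ge\bar\mu+\langle\beta-\xi,d\bar\mu\rangle$ shows that
$-g_\mu\le\mu(\beta)$ for all $\beta$. Hence $-g_\mu=\min\mu$ at such a point.
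At a corner, the two branches of $\frac1{2\pi}\arg F_0$ given by Lemma
\ref{l:sections} differ by an integer which is within $1/2$ of $-g_\mu$, and
is therefore $\min\mu$. Adding up the three jumps, and using $u\cdot H'\ge0$
to fix the sign, we find
$$u\cdot H'=\min(\mu_1+\mu_2)-\min\mu_1-\min\mu_2 .$$
This is the exponent of $q$ prescribed by \eqref{eq:monomials}. Summing over
the lifts of the middle Lagrangian gives the product of the theta series.
\end{proof}

\begin{theorem}\label{thm:sections}
There is a $G$-equivariant, $R$-linear, cohomologically fully faithful
functor $\Phi:\F_{sec}\to\mathrm{Perf}(Y')$ with $\Phi(L_\psi)\simeq\O(\psi)$.
\end{theorem}

\begin{proof}
{\bf Step 1.} By Lemma \ref{l:theta}, the directed subcategory with objects
$L_{k\rho}$ is concentrated in degree $0$, and modules over it are graded
modules over the ring $\bigoplus_{k\ge0}H^0(Y',\O(k\rho))$. Define $\Phi(L)$ by
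restricting the Yoneda module of $L$ to this subcategory, replacing it by a
strict module via the bar construction, and sheafifying. All these operations
are $G$-equivariant. The function $\psi+k\rho$ is ample for large $k$, so
Lemma \ref{l:theta} gives $\Phi(L_\psi)\simeq\O(\psi)$. Together with Serre
vanishing, it also gives:
\begin{equation}\label{eq:largek}
\Phi\text{ is bijective on }\Hom^*(L_{-k\rho},L_\psi)\text{ for }k\gg0 .
\end{equation}

All morphism complexes are perfect over $R$. By Nakayama's lemma, it suffices
to prove that the reduction $\Phi_0$ of $\Phi$ modulo $q$ is fully faithful.
Its target is $\mathrm{Perf}(Y'_0)$, and its source consists of closed exact
Lagrangians in $V'\setminus H'$. We work modulo $q$ for the rest of the proof.

{\bf Step 2.} We show that $\Phi_0$ is an isomorphism on
$\Hom^*(L,L)=H^*(L;\C)$, for $L=L_\psi$. A homomorphism
$\zeta:\pi_1(L)=\Gamma'\to\C$ defines a unipotent local system of rank $2$ on
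$L$. Weighting polygons by its holonomy gives an extension of the Yoneda
module of $L$ by itself, and hence a class in $\Hom^1(L,L)$. The computation
of Lemma \ref{l:theta}, with holonomy included, identifies the
sheafification of this module with the tensor product of $\O(\psi)$ and the
corresponding flat bundle on $Y'_0$. The class of this extension is
$\pm\zeta$ in \eqref{eq:HO}. So $\Phi_0$ is surjective in degree $1$. Both
rings are exterior algebras on $n$ generators of degree $1$, and the claim
follows.

{\bf Step 3.} For any twisted complex $Z$, the functor $\Phi_0$ is injective
on $\Hom^*(L,Z)$. Indeed, the composition pairing
$$\Hom^{n-*}(Z,L)\otimes\Hom^*(L,Z)\to\Hom^n(L,L)=\C$$
is perfect when $Z$ is a Lagrangian, by Poincar\'e duality
\cite[\S 12e]{SeBook}. It is then perfect for all $Z$ by the five lemma. So
every nonzero morphism is a factor of the top class of $L$, whose image is
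nonzero by Step 2.

{\bf Step 4.} Fix $L$ and $L'$. Resolve $\Phi(L)$ by sums of bundles
$\O(-k\rho)$, with $k$ strictly increasing along the resolution and so large
that \eqref{eq:largek} holds for both $L$ and $L'$. Truncate the resolution
after more than $n+1$ terms. By Lemma \ref{l:theta}, the result is the image
of a twisted complex $P$ built from the $L_{-k\rho}$. Since $\dim Y'_0=n$,
the augmentation $\Phi_0P\to\Phi_0L$ is a split epimorphism. By
\eqref{eq:largek}, $\Phi_0$ is bijective on $\Hom^*(P,L)$ and on
$\Hom^*(P,L')$. So the augmentation comes from a morphism $P\to L$. The map
from $L$ to the cone of this morphism is killed by $\Phi_0$, and hence
vanishes by Step 3. Therefore $L$ is a retract of $P$, and $\Phi_0$ is
bijective on $\Hom^*(L,L')$.
\end{proof}

By equivariance, $\Phi$ also embeds the orbit category of $\F_{sec}$ into
$\mathrm{Perf}(Y)$, taking $L_\psi$ to $\varpi_*\O(\psi)$.

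\section{From spheres to circle bundles}\label{s:lift}

Let $\cA$ be the orbit category of the spheres $\ell_i\subset H'$, defined
over $\C$ by counting polygons without weights. The counts are finite,
because the $\ell_i$ are simply connected and $\omega|_{\pi_2(H')}=0$, so that
the energy of a polygon is determined by its corners. Let $\cC$ be the orbit
category of the $C_i$ in $\F(V',H')$. All its objects have the same
curvature, so it is an ordinary $\Z/2$-graded $A_\infty$-category, which we
regard as linear over $\C$. Up to quasi-isomorphism, neither category depends
on the perturbation data. Homotopy units play no role in this section, and we
omit them.

An \emph{$A_N$-quasi-isomorphism} is a collection of multilinear maps which
satisfies the $A_\infty$-functor equations with at most $N$ inputs, and whose
linear term is a quasi-isomorphism.

\begin{proposition}\label{prop:lift}
For every $N\ge2$ there is $\epsilon_N>0$ such that, for
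$\epsilon<\epsilon_N$ and any choice of $\sigma$, there is an
$A_N$-quasi-isomorphism $\cA\to\cC$ taking $\ell_i$ to $C_i$.
\end{proposition}

\subsection{Fibered data}

Fix a smaller disc bundle $\cN_1\subset\cN$. Perturbation data $(J,K)$ on
$H'$ can be lifted to $\cN_1$, using a unitary connection on $\cL$ close to
the Chern connection. The lifted almost complex structure is $J$ on the
horizontal spaces and is standard on the fibers. The lifted Hamiltonian term
is $(1-r)\,\pr^*K$, whose vector field projects to that of $K$ and is
linear and unitary on the fibers. The connection may depend on the point of
the domain, but we keep it and $J$ standard along the boundary. We extend the
data arbitrarily outside $\cN_1$, and call them \emph{fibered}.

A polygon $u$ contained in $\cN_1$ projects to a polygon $v$ in $H'$. For
fixed $v$, the remaining equation is a linear Cauchy-Riemann equation for a
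section of $v^*\cL$, with boundary values in $S$. It makes sense on the whole
total space, and we call its solutions \emph{lifts} of $v$.

We begin with \emph{initial data}, for which $J$ is the integrable complex
structure, the connection is the Chern connection, and $K$ is any consistent
choice with nondegenerate chords. These data do not depend on $\epsilon$ or
$\sigma$. Over a chord $c$, the lifted flow rotates the fiber by some angle,
which we make nonzero modulo $2\pi$ by adding constants to the Floer
Hamiltonians. The rotated circle then meets $S$ transversely in two points.
They give generators $c\otimes\one$ and $c\otimes\pt$, which have \emph{fiber
degrees} $0$ and $1$ for the standard grading of circles in $\C^*$.

\begin{lemma}\label{l:confine}
Given $N$ and $E$, there is a constant $c_1$ with the following property for
all small $\epsilon$. For the initial data, every disc or polygon with
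boundary on the circle bundles, with at most $N$ inputs and energy at most
$E$, is contained in $\{r\le c_1\epsilon\}$. The same holds for all lifts of
polygons in $H'$ satisfying these bounds.
\end{lemma}

\begin{proof}
All constants below are independent of $\epsilon$ and $\sigma$. Give the
domain $\Sigma$ a metric in which the ends and necks are strips of width $1$,
and the remaining parts vary in a compact family. Lift $u$ to the universal
cover of $V'$. The circle bundles lift to compact sets, so after a deck
transformation $u(\partial\Sigma)$ lies in a fixed compact set. Every point of
$\Sigma$ is at bounded distance from $\partial\Sigma$. The monotonicity lemma,
applied to the graph of $u$, therefore confines $u$ to a fixed compact set
$Z$.

On the universal cover $\cL$ is holomorphically trivialized. Let $w$ be the
resulting fiber coordinate on the preimage of $\cN_1$. The ratio $w/\Theta_0$
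extends continuously over the hypersurface, with positive values there, so it
has a logarithm. Cutting off this logarithm extends $w$ to a continuous
function on the universal cover, which vanishes only on the hypersurface.

The function $w$ is holomorphic on $\cN_1$ for the initial data, and the
Hamiltonian vector fields are linear on the fibers. Hence on $u^{-1}(\cN_1)$
we have
$$\bar\partial(w\circ u)=a\cdot(w\circ u)$$
for a uniformly bounded $(0,1)$-form $a$. Extend $a$ by zero, and solve
$\bar\partial g=a$ with $\mathrm{Re}\,g=0$ on $\partial\Sigma$. The function
$\mathrm{Re}\,g$ is obtained by integrating $a$ against the gradient of the
Dirichlet Green function. This gradient has uniformly bounded $L^1$ norm,
since it decays exponentially along the strips. So $\mathrm{Re}\,g$ is
uniformly bounded.

The function $\phi=e^{-g}(w\circ u)$ is continuous and bounded, and satisfies
$|\phi|\le c_2\sqrt\epsilon$ along $\partial\Sigma$ and far out on the ends.
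It is holomorphic wherever $|\phi|<c_3$, because $|w|$ is bounded below on
the part of $Z$ outside $\cN_1$. Its degree over any value of modulus greater
than $c_2\sqrt\epsilon$ is zero. If that modulus is also less than $c_3$, all
preimages count positively, so there are none. Since $\Sigma$ is connected,
$|\phi|\le c_2\sqrt\epsilon$ everywhere. For lifts, $\phi$ is holomorphic on
all of $\Sigma$ and the same conclusion holds.
\end{proof}

\subsection{Proof of Proposition \ref{prop:lift}}

The energy of a polygon with boundary on the circle bundles is determined by
its corners and by $\nu$. For a rigid polygon, $\nu$ is determined by
\eqref{eq:degree}. Hence rigid polygons with at most $N$ inputs have energy
bounded independently of $\epsilon$ and $\sigma$. We choose $\epsilon_N$ so
that Lemma \ref{l:confine} places them, and the lifts of rigid polygons in
$H'$, well inside $\cN_1$.

This remains true after a small perturbation of the fibered data. For
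polygons in $V'$ it follows from Gromov compactness. For lifts it follows
from the proof of the lemma: there is no bubbling in $H'$, so $dv$ is
uniformly bounded and the form $a$ changes only slightly.

A generic small perturbation achieves regularity. First make the data on $H'$
regular. Next vary the connection, and add to $K$ real-valued $1$-forms on
the domain. This does not affect $v$. Unless $v$ is a stationary strip, it
changes the equation for the lift by an arbitrary term of order zero near a
generic point, so all such lifts become regular. Lifts of stationary strips
are strips in the plane, and are automatically regular. Polygons which leave
$\cN_1$ are made regular by perturbing outside $\cN_1$.

In a fiber, the two congruent circles bound two crescents, whose
contributions cancel, and a lens which contains the origin. So stationary
strips contribute
\begin{equation}\label{eq:fiber}
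c\otimes\one\mapsto0,\qquad c\otimes\pt\mapsto\pm q\;c\otimes\one
\end{equation}
to the differential.

We claim that $\iota(c)=c\otimes\one$ commutes with $\m_d$ for $d\le N$. Let
$u$ be a rigid polygon whose inputs all have fiber degree $0$, and whose
projection $v$ is not a stationary strip. By additivity of the index,
$$0=\dim(v)+2\,u\cdot H'+(\text{fiber degree of the output}),$$
where $\dim(v)\ge0$ is the dimension of the moduli space containing $v$. So
$v$ is rigid, $u$ avoids $H'$, and the output has fiber degree $0$.

Conversely, fix a rigid $v$, and trivialize $v^*\cL$ compatibly with the
given trivializations along the boundary. The nowhere vanishing lifts of $v$
are the solutions, on a fixed pointed disc, of Floer's equation for the exact
circle $S\subset\C^*$, with a Hamiltonian term generating rotations. Their
count is a chain-level representative of the $d$-fold product on $HF^*(S,S)$
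\cite[\S 8]{SeBook}. The Floer differentials in $\C^*$ vanish, and $\one$ is
the unit; this does not depend on the trivializations, since the framing of
$S$ is preserved by rotations. So the signed count of lifts is $1$. The
linearized operator of $u$ is an extension of that of $v$ by the vertical
operator, which has index $0$ and corners of degree $0$. For product spin
structures, the sign of $u$ is thus the product of the two signs. This proves
the claim.

Finally, filter the Floer complexes by the action of the chord $c$. Strips
with nonstationary projection change this action strictly. By
\eqref{eq:fiber}, on the associated graded complexes $\iota$ is a direct sum
of copies of the quasi-isomorphism $\C\to(R\xrightarrow{\,\pm q\,}R)$. So
$\iota$ is a quasi-isomorphism. \qed

\section{Circle bundles as matrix factorizations}\label{s:mf}

We now choose the perturbation data differently. Most of the discussion
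concerns one index $i$ at a time, and we drop it from the notation.

\subsection{Choice of data}\label{ss:choice}

Let $\lambda_L$ be the canonical primitive of $\omega$ on a Weinstein
neighborhood $\mathcal{U}$ of the torus $L$. For small $\epsilon$ and $\sigma$,
this neighborhood contains $L^+$, $L^-$ and $C$. The map
$\pi_1(\mathcal{U})\to\pi_1(V')$ is injective and $\pi_2(V')=0$. So any polygon
with boundary on these three Lagrangians is homotopic into $\mathcal{U}$
relative to its boundary, and
\begin{equation}\label{eq:local}
E(u)=\epsilon\,\nu(u)+\textstyle\sum_{k\ge1}\act_L(x_k)-\act_L(x_0),
\end{equation}
where $\act_L$ denotes the action for $\lambda_L$. As $\sigma\to0$, the tori
$L^\pm$ converge to $L$, and $L^-\cap C$ converges to $\ell$. With suitably
normalized primitives, all the actions $\act_L$ therefore tend to zero with
$\sigma$ and the Floer Hamiltonians.

We first fix $\epsilon$, small compared with the size of the product
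coordinate chart, and set $\eta=\epsilon/10n$. We then choose $\sigma$ and the
data so that the following conditions hold.
\begin{enumerate}
\item[(a)] The conclusion of Lemma \ref{l:energy} holds, and
$|\act_L(x)|\le\eta$ for all generators $x$ between $L^+$, $L^-$ and $C$.
\item[(b)] There are no chords between $L^+$ and $C$.
\item[(c)] In product coordinates, the data for the pairs $(L^-,C)$,
$(C,L^-)$, $(C,C)$, for the triple $(C,L^-,C)$, and for the unit of $C$ are
products of regular data on $T^*\ell$ and on $\C$. The Floer datum on
$T^*\ell$ comes from a Morse function on $\ell$ with two critical points.
\end{enumerate}

\subsection{A curved twisted complex}

For a generator $x$ between the objects $L^\pm$, set
$\wt(x)=\act_L(x)-\act(x)$, and set $\wt(q)=1$. Comparing \eqref{eq:energy}
with \eqref{eq:local}, we see that all operations among $L^+$ and $L^-$
preserve this weight.

By Theorem \ref{thm:sections}, the cohomology of this subcategory vanishes in
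negative degrees. Moreover, $\Hom^0(L^-,L^+)$ and $\Hom^0(L^+,L^-)$ are free of
rank one over $R$, with generators whose two composites equal $q$ times the
same unit. Choose generating cocycles $a$ and $b$ which are homogeneous for
the weight. The unit is then a constant, and $\wt(a)+\wt(b)=1$. After adding
a constant to the primitive of $\lambda$ on $L^-$, we may assume that
$\wt(a)=\wt(b)=1/2$.

\begin{lemma}\label{l:MC}
After rescaling $b$, there is an odd endomorphism
$\delta=\sum_{j\ge1}\delta_j$ of $L^+\oplus L^-[1]$ such that $\delta_1=a+b$,
the entries of $\delta_j$ have degree $1-j$ and weight $j/2$, and
\begin{equation}\label{eq:MC}
\textstyle\sum_{d\ge1}\m_d(\delta,\dots,\delta)=W_0\,e^+ .
\end{equation}
\end{lemma}

\begin{proof}
We solve \eqref{eq:MC} by induction on the weight. In weight $j/2$ it says
that $\m_1\delta_j$ equals an expression in $\delta_1,\dots,\delta_{j-1}$,
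which is a cocycle of degree $2-j$ by the $A_\infty$-relations. For $j=2$ we
make its class vanish by rescaling $b$. For $j>2$ it vanishes because the
degree is negative. The complexes are bounded, so all sums are finite.
\end{proof}

Let $\bM_i=(L_i^+\oplus L_i^-[1],\delta)$. As usual, we define operations
$\m_d^\delta$ among the $\bM_i$, the $C_i$ and their translates by inserting
$\delta$ in all possible ways. Since $\delta$ is not nilpotent, convergence
has to be checked.

\begin{lemma}\label{l:convergence}
The sums defining $\m_d^\delta$ converge $q$-adically.
\end{lemma}

\begin{proof}
Fix the inputs and the output. Consider a polygon with $k$ further inputs,
which are terms $q^{m_l}x_l$ of $\delta_{j_l}$, and let
$\mathsf{j}=\sum j_l\ge k$. By \eqref{eq:degree} we have
$\nu=-\mathsf{j}/2+O(1)$. By the definition of the weight,
$\act(x_l)\le m_l-j_l/2+\eta$. So \eqref{eq:energy} and Lemma \ref{l:energy}
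give
$$-\eta k\le u\cdot H'+\tfrac12(1-\epsilon)\mathsf{j}+
\textstyle\sum m_l-\tfrac12\mathsf{j}+\eta k+O(1).$$
The total exponent of $q$ is therefore
$u\cdot H'+\sum m_l\ge(\epsilon/2-2\eta)k-O(1)$, which tends to infinity
with $k$.
\end{proof}

Thus the $\bM_i$ and the $C_i$ are objects of a single strictly unital
$A_\infty$-category. They all have curvature $W_0$, so $\m_1^\delta$ squares
to zero. Let $\cB\subset\MF(Y,\pm q)$ be the full subcategory with objects
$E_i$, where the sign is the one obtained by writing \eqref{eq:MC} in dg
conventions.

\begin{lemma}\label{l:MisB}
The orbit category of the $\bM_i$ is quasi-isomorphic to $\cB$. Before
passing to orbits, the endomorphism ring of\/ $\bM_i$ is that of
$E'_{\alpha_i,\psi_i}$.
\end{lemma}

\begin{proof}
The morphism complexes between the $L_i^\pm$ are bounded and free over $R$.
So the embedding of their orbit category given by Theorem \ref{thm:sections}
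is represented by a strictly unital $R$-linear $A_\infty$-functor, with
values in the dg category of vector bundles on $Y$ and \v Cech complexes. Such
a functor acts on solutions of \eqref{eq:MC} and on their morphisms, all sums
being finite for degree reasons. \v Cech complexes vanish in negative degrees,
so the image of $\delta$ is just the image of $\delta_1$ under the linear
term. By the choice of $a$ and $b$, it is a factorization isomorphic to $E_i$.

To see that the functor is fully faithful, replace $\delta_j$ by
$t^j\delta_j$, where $t$ is a central variable of degree $1$. The morphism
complexes become $\Z$-graded complexes of free $\C[t]$-modules, bounded
below. Our map is a quasi-isomorphism modulo $t$. Hence it is a
quasi-isomorphism, and it remains one at $t=1$. The same argument on $Y'$
gives the second statement.
\end{proof}

\subsection{The isomorphism}

\begin{proposition}\label{prop:iso}
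For sufficiently small $\epsilon$, the objects $C$ and $\bM$ are isomorphic.
\end{proposition}

\begin{proof}
By (b), $\hom(\bM,C)=CF(L^-,C)$ and $\hom(C,\bM)=CF(C,L^-)$ as $R$-modules.
By (c), each of these, as well as $CF(C,C)$, is the tensor product of
$H^*(\ell)$ with a planar Floer complex having two generators. We name the
generators that involve $1\in H^0(\ell)$ as follows:
$$\begin{array}{lll}
y,\ x\in CF(L^-,C), & |y|=-1, & |x|=0;\\
x',\ y'\in CF(C,L^-), & |x'|=1, & |y'|=2;\\
\one,\ \pt\in CF(C,C), & |\one|=0, & |\pt|=1.
\end{array}$$
Here $x$ and $x'$ lie at one corner of the thin cap, $y$ and $y'$ lie at the
other, and the grading of $C$ is normalized so that $|x|=0$. The other
generators have degrees larger by $n-1\ge2$. All degrees lie between $-1$ and
$n+1$.

{\bf Step 1.} Consider a polygon whose output and at most two of whose inputs
are among these generators, and whose other $k$ inputs are terms of $\delta$.
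We claim that $\nu\ge0$. Suppose that $\nu\le-1$. By \eqref{eq:degree},
$k\le\mathsf{j}\le2|\nu|+2n+3$, with $\mathsf{j}$ as in Lemma
\ref{l:convergence}. By \eqref{eq:local} and (a),
$$\epsilon|\nu|\le2\eta(k+3)\le(4n+16)\,\eta\,|\nu| .$$
This is impossible, since $\eta=\epsilon/10n$ and $n\ge3$.

{\bf Step 2.} No term involving $\delta$ contributes to $\m_1^\delta(y)$,
$\m_1^\delta(x')$ or $\m_2^\delta(x,x')$. Indeed, by (b) a string of
insertions must begin and end on $L^-$. The element $\delta_j$ exchanges $L^+$
and $L^-$ exactly when $j$ is odd, so $\mathsf{j}$ is even and
$\mathsf{j}\ge2$. By \eqref{eq:degree} and Step 1, the outputs would have
degrees at most $-2$, $0$ and $-1$ respectively. There are no such
generators.

{\bf Step 3.} For the same reason, the polygons that compute these three
quantities have $\nu=0$, and those that compute $\m_1(\pt)$ have
$\nu\in\{0,1\}$. By \eqref{eq:local} they have energy less than $2\epsilon$.
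Every end has one side on $C$, so by monotonicity they stay in the product
chart. By (c), they are products of solutions in the two factors. The same
applies to the discs that define the unit of $C$, which is therefore $\one$.

In $T^*\ell$ the differential vanishes and $1\cdot1=1$. In the plane, the thin
cap is a strip from $y$ to $x$ and also a strip from $x'$ to $y'$, and it
contains the origin. The lens between $S$ and its push-off is a strip from
$\pt$ to $\one$, and also contains the origin. Finally, the line cuts one of
the two crescents into two triangles, one of which has corners $x'$, $x$ and
$\pt$. Hence
\begin{equation}\label{eq:four}
\m_1^\delta y=\pm qx,\qquad \m_1^\delta x'=\pm qy',\qquad
\m_1\pt=\pm q\one,\qquad \m_2^\delta(x,x')=\pm\pt .
\end{equation}

{\bf Step 4.} Since $\m_1^\delta$ squares to zero and $q$ is not a zero
divisor, the first two equations show that $x$ and $y'$ are cocycles. Now
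apply $\m_1$ to the last equation. The Leibniz rule gives
$q\,\m_2^\delta(x,y')=\pm q\one$, and so
$$\m_2^\delta(x,y')=\pm\one .$$
Thus $C$ is a retract of $\bM$. It is nonzero by Proposition
\ref{prop:lift}, since $HF^*(\ell,\ell)\ne0$. By Lemmas \ref{l:MisB} and
\ref{l:Bside}(3), $\bM$ has no nontrivial idempotents. So $x$ is an
isomorphism.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{s:proof}

Fix $N$, choose $\epsilon<\epsilon_N$ small enough for Proposition
\ref{prop:iso}, and choose $\sigma$ as in \S\ref{ss:choice}. By Proposition
\ref{prop:iso} and Lemma \ref{l:MisB}, $\cC$ is quasi-isomorphic to $\cB$. By
Proposition \ref{prop:lift} there is therefore an $A_N$-quasi-isomorphism
$\cA\to\cB$ taking $\ell_i$ to $E_i$. Up to quasi-isomorphism, neither $\cA$
nor $\cB$ depends on $N$, so we can apply the following standard observation.

\begin{lemma}
Let $\cA$ and $\cB$ be $A_\infty$-categories over $\C$ with the same finite
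set of objects and with finite-dimensional cohomology. If for every $N$ there
is an $A_N$-quasi-isomorphism $\cA\to\cB$ which is the identity on objects,
then $\cA$ and $\cB$ are quasi-isomorphic.
\end{lemma}

\begin{proof}
Pass to minimal models. The coefficients of an $A_\infty$-functor, together
with those of an inverse of its linear term, are countably many unknowns
subject to countably many polynomial equations. By assumption every finite
subsystem has a solution, so the equations generate a proper ideal. The
residue field of a maximal ideal containing it has countable dimension over
$\C$, and hence equals $\C$. This gives a solution of the whole system.
\end{proof}

So $\cA\simeq\cB$. It remains to restore the Novikov weights, which we do as
for balanced curves in \cite{SeGenus2}. The canonical bundle of $H'$ is $\cL$,
whose Chern form is $\omega$, and the spheres are simply connected. By the
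Chern-Weil formula, the Fredholm index of a polygon plus twice its energy is
a sum of terms attached to the corners. A rigid polygon with $d$ inputs has
Fredholm index $2-d$. Its energy is therefore
$$\tfrac12(d-2)+\textstyle\sum_{k\ge1}\mathsf{e}(c_k)-\mathsf{e}(c_0)$$
for certain real numbers $\mathsf{e}(c)$ attached to the chords. Rescale the
generators by the corresponding powers of $T$. The full subcategory
$\cA_\Lambda\subset\F(H)$ formed by the images of the $\ell_i$ then becomes
$\cA\otimes\Lambda$, with $\m_d$ multiplied by $T^{(d-2)/2}$.

This rescaling preserves quasi-isomorphisms, since we can multiply the $d$-th
term of a functor by $T^{(d-1)/2}$. Applied to $\cB\otimes\Lambda$, it
multiplies the differential by $T^{-1/2}$. The factor in front of the \v Cech
differential is removed by rescaling \v Cech cochains according to their
degree. What remains is the multiplication of both maps of each factorization
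by $T^{-1/2}$, which turns it into a factorization of $\pm T^{-1}q$. By flat
base change, $\cA_\Lambda$ is thus quasi-isomorphic to the full subcategory of
$\MF(Y_\Lambda,\pm T^{-1}q)$ with objects $E_i$.

Lemma \ref{l:Bside} applies equally to this potential. It shows that
$$D^\pi\cA_\Lambda\simeq D^\pi\MF(Y_\Lambda,\pm T^{-1}q),$$
and that $\cA_\Lambda$ is homologically smooth. By Theorem \ref{thm:autogen},
$\cA_\Lambda$ split-generates $\F(H)$ and the closed-open map is an
isomorphism. This proves Theorem \ref{thm:main} and Corollary
\ref{cor:main}. \qed

\section{Examples}\label{s:examples}

\subsection{Theta divisors}

Let $d_1=\dots=d_n=1$. The theta divisor of a general principally polarized
abelian variety is smooth, and Theorem \ref{thm:main} applies to it. The
mirror $Y$ is a small resolution of the $n$-th fiber power of the Tate curve.
In other words, it is the formal neighborhood of the cuspidal fiber in a
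Kuga-Sato variety. The special fiber is irreducible: it is the toric variety
of the $n$-dimensional permutohedron, with opposite boundary divisors glued
to each other. It has $n!$ points near which $q$ is the product of $n+1$
coordinates, in agreement with $\chi(H)=(-1)^{n-1}n!$.

\subsection{The symmetric square of a plane quartic}

For $n=3$, a smooth theta divisor is the symmetric square of a
non-hyperelliptic curve of genus $3$. It is a minimal surface of general
type, with $p_g=h^{1,0}=3$ and $K^2=6$. The permutohedron is the truncated
octahedron. The critical locus of the mirror consists of seven surfaces,
whose normalizations are four del Pezzo surfaces of degree $6$ and three
copies of $\mathbb{P}^1\times\mathbb{P}^1$. They are glued along twelve
rational curves, which meet at six points. The Betti numbers of $H$ are
$1,6,16,6,1$. By Corollary \ref{cor:main}, the Hochschild cohomology of the
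category of matrix factorizations has even part of dimension $18$ and odd
part of dimension $12$.

\end{document}
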